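\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Rm}{\mathbb R^{n+1}_-}
\newcommand{\M}{\mathbf M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\ap}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\sm}{\sigma}
\newcommand{\ld}{\lambda}
\newcommand{\Ld}{\Lambda}
\newcommand{\vep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\pf}{\noindent{\it Proof. }}
\newcommand{\rk}{\noindent{\it Remark. }}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}
\numberwithin{equation}{section}

\title[Nonlocal Pucci and Bellman equations]{Second derivative estimates and optimal exponents for nonlocal Pucci and Bellman equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

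\begin{document}

\begin{abstract}
In this paper, we prove $C^{2,\gm}$-estimates for elliptic and parabolic nonlocal Pucci equations of every order $\sm\in(1,2)$, with no Cordes type condition on the ellipticity constants $\ld<\Ld$. For $\sm\le1$, the optimal regularity exponent of the elliptic Pucci equation is exactly $1+\sm$. For general Bellman equations of order $\sm\in(1,2)$, the optimal $\ap$ in the $C^{\sm+\ap}$-estimate is comparable to $\ld/\Ld$, so that $C^{1,1}$-regularity fails even for smooth kernels. For elliptic equations with homogeneous kernels, $\ap$ is bounded below independently of $\ld$ and $\Ld$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Nonlocal Pucci and Bellman equations.}
In this paper, we ask how smooth the solutions of convex nonlocal equations are. Kim and Lee \cite[Theorems 7.6 and 7.8]{KL} obtained $C^{2,\ap}$-estimates for parabolic equations of order $\sm\in(1,2)$ under a Cordes type condition, namely that the two ellipticity constants are close; see \cite{CS2} for the elliptic case. Without this condition one has the nonlocal Evans--Krylov theorem, which gives $C^{\sm+\ap}$-estimates for an unspecified small $\ap$ depending on the ellipticity. It is due to Caffarelli and Silvestre \cite{CS3} for smooth kernels and to Serra \cite{Se} for rough kernels, including the Pucci equation; see also \cite{JX}, and \cite{CK,DZ} for the parabolic case. That theorem reaches second derivatives only when $\sm$ is close to $2$. For second order Bellman equations, solutions with non-Lipschitz Hessian were found recently in \cite{F}.

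We consider the Bellman equations
\begin{equation}\label{bell}
\sup_{a}\,(L_{k_a}u+f_a)-\pa_tu=0\ \text{ in }Q_1,\qquad L_ku(z)=\int_{\R^n}\mu(u,z,y)\,k(y)\,d\nu(y).
\end{equation}
Here $z=(x,t)$, $\mu(u,z,y)=u(x+y,t)+u(x-y,t)-2u(x,t)$ and $d\nu=|y|^{-n-\sm}dy$ with $0<\sm<2$. The index set is arbitrary, and a {\it kernel} is an even measurable function $k$ with
\begin{equation}\label{ell}
0<\ld\le k\le\Ld .
\end{equation}
These equations form the {\it Bellman class}. Those in which every $k_a$ is homogeneous of degree zero form the {\it stable class}. The {\it Pucci class} consists of the equations
\begin{equation}\label{pucci}
\M^+u+f-\pa_tu=0\ \text{ in }Q_1,\qquad \M^+u(z)=\int_{\R^n}\Phi(\mu(u,z,y))\,d\nu(y),
\end{equation}
where $\Phi(s)=\Ld s^+-\ld s^-$. Concave equations, and the operator $\M^-u=-\M^+(-u)$, are covered by changing the sign of $u$.

We call $\ap\in(0,1)$ {\it admissible} for a class if data in $C^\ap$ give an interior $C^{\sm+\ap}$-estimate; the precise definition is \eqref{est} below. Our results are the following.

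\begin{itemize}
\item {\it Pucci class.} If $\sm>1$, there is $\gm>0$ such that every $\ap\le2-\sm+\gm$ is admissible. Thus solutions with Lipschitz data are $C^{2,\gm}$ for all $\ld,\Ld$. If $\sm\le1$, every $\ap<1$ is admissible for the elliptic equation (Theorem \ref{main}). The exponent $1+\sm$ cannot be exceeded, even for $f=0$ and smooth exterior data (Theorem \ref{ceiling}).

\item {\it Bellman class.} If $\sm>1$, the supremum $\ap_*$ of the admissible exponents satisfies
$$c\,\ld/\Ld\le\ap_*\le C\,\ld/\Ld,$$
with $c,C>0$ depending only on $n$ and $\sm$ (Theorems \ref{lower} and \ref{example}). The examples are translation-invariant, have smooth kernels, exist in every dimension and are not $C^{1,1}$. So the Cordes type condition in \cite{KL} cannot be removed in general.

\item {\it Stable class.} If $\sm>1$, the elliptic equation has an admissible exponent which depends only on $n$ and $\sm$, and not on $\ld$ or $\Ld$ (Theorem \ref{stable}).
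\end{itemize}

Constants are allowed to depend on $\sm$. The parabolic results concern classical solutions, as in \cite{DZ}. In the elliptic case, viscosity solutions with H\"older data are classical by \cite{Se}, so the results apply to them (see Corollary \ref{dir}). We do not determine the best $\gm$.

\subsection{Outline}
Section 2 contains estimates for a dyadic decomposition. In Section 3, we reduce admissibility to Liouville theorems, by a variant of the blow-up method of \cite{Se}. In Section 4, we show that entire solutions of subquadratic growth are convex. Convexity of blow-ups is familiar from obstacle problems \cite{CRS,RTW}, and one-sided second derivative bounds for nonlocal equations are studied in \cite{CDV,RTW}. Here convexity replaces the Harnack inequality in the Evans--Krylov argument. It leads in Section 5 to a hole-filling inequality, in the sense of \cite{W}, and to the positive results for the Bellman and stable classes. Section 6 constructs the singular solutions. Finally, Section 7 treats the Pucci equation. It is linear on convex functions, which settles all exponents below $2$, and a small perturbation argument in the spirit of \cite{Sa,Y} carries us past $2$.

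\subsection{Notations and Definitions}
\begin{itemize}
\item We work in two settings: the {\it parabolic} one, with $1<\sm<2$, and the {\it elliptic} one, with $0<\sm<2$. Proofs are written in parabolic notation. In the elliptic setting the variable $t$ is to be deleted.

\item $\Rm=\R^n\times(-\infty,0]$, $Q_r=B_r\times(-r^\sm,0]$, $Q_r(z)=z+Q_r$ and $\delta_r(x,t)=(rx,r^\sm t)$. We set $|z|=|x|\vee|t|^{1/\sm}$. This defines a metric, and the spaces $C^\ap$ for the data refer to it.

\item $\Pi$ is the space of polynomials $P(x)+ct$ with $\deg P\le2$. We set
$$E(u;Q)=\inf_{P\in\Pi}\sup_Q|u-P|,\qquad [u]_{\bt;Q}=\sup_{Q_r(z)\subset Q}r^{-\bt}E(u;Q_r(z)),$$
and $[u]_\bt=[u]_{\bt;\Rm}$. For non-integer $\bt\in(\sm,\sm+1)$, the norm $\sup_Q|u|+[u]_{\bt;Q}$ is the usual parabolic $C^\bt$-norm, in Campanato's form. For $\bt=2+\gm$, it controls $D^2u$ in $C^\gm$ and $\pa_tu$ in $C^{2+\gm-\sm}$.

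\item A {\it classical solution} is a function $u$ on $\R^n\times(-1,0]$ which is continuous in $Q_1$, satisfies $[u]_{p;Q_\rho}<\infty$ for some $p>\sm$ and all $\rho<1$, and solves the equation pointwise.

\item As in \cite{KL}, tails are measured in $L^1_\omega=L^1(\omega\,dy)$, with $\omega(y)=(1+|y|)^{-n-\sm}$. We set
$$|u|_\ap=\|u\|_{C^\ap(Q_1)}+\sup_t\|u(\cdot,t)\|_{L^1_\omega}+\sup\frac{\|u(\cdot+h,t)-u(\cdot,s)\|_{L^1_\omega}}{|(h,t-s)|^\ap},$$
where $|h|\le1$ and $s,t\in(-1,0]$. This is at most $C\|u\|_{C^\ap(\R^n\times(-1,0])}$. Some regularity of the tails is necessary, even for the Pucci equation \cite[Section 5]{Se}.

\item An exponent $\ap\in(0,1)$ is {\it admissible} for a class if there is $C=C(n,\sm,\ld,\Ld,\ap)$ such that every classical solution of every equation of the class satisfies
\begin{equation}\label{est}
[u]_{\sm+\ap;Q_{1/2}}\le C\Bigl(|u|_\ap+\sup_a\,[f_a]_{C^\ap(Q_1)}\Bigr).
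\end{equation}
Finiteness of the left side is part of the conclusion.

\item $a\lesssim b$ means $a\le Cb$ with $C$ depending only on $n$ and $\sm$. In Section 2, $C$ may also depend on the exponents $p,q$.
\end{itemize}

\section{Parabolic dyadic estimates}

The letters $p,q$ always denote exponents with
\begin{equation}\label{pq}
\sm<p\le q<\sm+1,\qquad q-p<\sm .
\end{equation}
For a continuous function $w$ on $\Rm$, we set
$$\|w\|_{p,q}=\sup_{z\in\Rm,\ r>0}\frac{E(w;Q_r(z))}{r^p(1+r+|z|)^{q-p}},$$
so that $\|w\|_{\bt,\bt}=[w]_\bt$. Fix $\varphi\in C_c^\infty(B_1\times(-1,0))$ with $\int P\varphi=P(0)$ for all $P\in\Pi$. For dyadic $r\in2^{\mathbb Z}$, put
$$w^r(z)=\int w(z+\delta_r\zeta)\varphi(\zeta)\,d\zeta,\qquad w_r=w^r-w^{2r}.$$
Sums over $r$ are always over dyadic $r$. We call a derivative $D^i\pa_t^j$ {\it high} if it annihilates $\Pi$; in this case $i+\sm j\ge\sm+1$. Since $P^r=P$ for $P\in\Pi$, we have
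\begin{equation}\label{dy}
|w-w^r|(z)+r^{i+\sm j}|D^i\pa_t^jw_r(z)|\lesssim E(w;Q_{2r}(z))\qquad(i+j\le3),
\end{equation}
and the high derivatives of $w^r$ obey the same bound as those of $w_r$. In particular,
\begin{equation}\label{dec}
w=w^\rho+\sum_{r<\rho}w_r\qquad\text{for every dyadic }\rho .
\end{equation}
Let $Tw\in\Pi$ be the polynomial which has the same value and the same derivatives $D,D^2,\pa_t$ at $0$ as $w^1$.

\begin{lemma}\label{basic}
Let $\|w\|_{p,q}\le1$.

$(a)$ The functions $w-Tw$ and $\pa_t(w-Tw)$ are locally bounded and equicontinuous, uniformly in $w$. If $\sm>1$, the same holds for $D(w-Tw)$.

$(b)$ If $R\ge1$, $z,z'\in Q_R$ and $d=|z-z'|$, then $|\pa_tw(z)-\pa_tw(z')|\lesssim R^{q-\sm}$ and
\begin{equation}\label{dom}
|\mu(w,z,y)-\mu(w,z',y)|\lesssim\sum_rr^p(R+r+|y|)^{q-p}\Bigl(1\wedge\frac{|y|}r\Bigr)^2\Bigl(1\wedge\frac dr\Bigr).
\end{equation}
The right side is in $L^1(\nu)$. If $\sm>1$ and $|y|\ge1$, it is at most $C_R\,d\,|y|^{q-1}$.
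\end{lemma}

\pf (a) The high derivatives of $w^1$ are locally bounded, so $w^1-Tw$ is locally bounded in $C^2$. By \eqref{dy} and $p>\sm$, the series $\sum_{r<1}w_r$ and $\sum_{r<1}\pa_tw_r$ converge locally uniformly, uniformly in $w$. So does $\sum_{r<1}Dw_r$ if $p>1$.

(b) We use \eqref{dec}. By \eqref{dy}, the contribution of $w_r$ to the left side of \eqref{dom} is bounded by the $r$-th term of the sum. For fixed $y$, the contribution of $w^\rho$ is $O(\rho^{q-3})$, which vanishes as $\rho\to\infty$. Since $q-p<\sm$, the integral of the sum against $\nu$ is bounded by a multiple of
$$\sum_rr^{p-\sm}(R+r)^{q-p}(1\wedge R/r)\lesssim R^{q-\sm}.$$
The same series bounds $|\pa_tw(z)-\pa_tw(z')|$, the contribution of $w^\rho$ now being $O(\rho^{q-\sm-1})$. For the last assertion, replace $1\wedge(d/r)$ by $d/r$ and sum separately over $r\le|y|$ and $r>|y|$. \qed

\medskip
Although $L_kw$ may diverge when $\|w\|_{p,q}<\infty$, Lemma \ref{basic} allows us to define
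$$\cD_kw(z',z)=\int\bigl[\mu(w,z',y)-\mu(w,z,y)\bigr]k(y)\,d\nu-\pa_tw(z')+\pa_tw(z).$$
This does not change when an element of $\Pi$ is added to $w$. For bounded $w$, it is the increment of $(L_k-\pa_t)w$ from $z$ to $z'$.

\begin{lemma}\label{lin}
If $\|w\|_{p,q}<\infty$ and $\cD_kw\equiv0$ for one homogeneous kernel $k$, then $w\in\Pi$.
\end{lemma}

\pf Each $w_r$ is an integral of translates of $w$ against a compactly supported function of mean zero. By Fubini's theorem, $(L_k-\pa_t)w_r=0$. Also $|w_r(z)|\le C_r(1+|z|)^{q-p}$, and $q-p<1\wedge\sm$. By \cite[Theorem 2.1]{FR}, a solution of this equation in $\Rm$ with growth exponent $\theta<\sm$ is a polynomial in $x$ of degree at most $\theta$. So $w_r$ is constant. By \eqref{dec}, $w$ and $w^\rho$ have the same high derivatives, and these tend to zero as $\rho\to\infty$. \qed

\begin{lemma}\label{cut}
Let $\phi(r)=r^q\vee\vep r^p$ with $0<\vep\le1$. Fix a smooth function $\eta$ on $\Rm$ with $\eta=1$ in $Q_{1/2}$ and $\eta=0$ outside $Q_{3/4}$. If $|u|\le1$ in $Q_1$ and $E(u;Q_r(z))\le\phi(r)$ whenever $Q_r(z)\subset Q_1$, then
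$$E(\eta u;Q_r(z))\le C\phi(r)\qquad\text{for all }z\in\Rm,\ r>0 .$$
Here $C$ depends only on $n,\sm$ and a lower bound for $\sm+1-q$.
\end{lemma}

\pf Write $\eta u=\eta u^{\rho_0}+\sum_{\rho<\rho_0}\eta u_\rho$ with a fixed small $\rho_0$. By \eqref{dy} and Taylor's formula,
$$E(\eta u^{\rho_0};Q_r(z))\le C(1\wedge r)^{\sm+1},\qquad E(\eta u_\rho;Q_r(z))\le C\phi(\rho)(1\wedge r/\rho)^{\sm+1}.$$
Now sum, using $\phi(\rho)\le\phi(r)\bigl((\rho/r)^p\vee(\rho/r)^q\bigr)$. \qed

\section{Some results by blow-up}

\begin{definition}
Let $\vep\ge0$, and let $\|w\|_{p,q}<\infty$ for some $p,q$. We call $w$ an {\rm $\vep$-solution} of the Bellman $($stable$)$ class if for every $z\in Q_{1/\vep}$ there is a kernel $($a homogeneous kernel$)$ $k_z$ such that
\begin{equation}\label{entB}
\cD_{k_z}w(z',z)\le\vep\qquad\text{for all }z'\in Q_{1/\vep}.
\end{equation}
We call $w$ an {\rm $\vep$-solution} of the Pucci class if, for all $z,z'\in Q_{1/\vep}$,
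\begin{equation}\label{entP}
\Bigl|\int\bigl[\Phi(\mu(w,z',y))-\Phi(\mu(w,z,y))\bigr]d\nu-\pa_tw(z')+\pa_tw(z)\Bigr|\le\vep .
\end{equation}
An {\rm entire solution} is a $0$-solution, with $Q_\infty=\Rm$. For $\bt\in(\sm,\sm+1)$, we denote by $\cS_\bt$ the set of entire solutions of the class at hand which satisfy $[w]_\bt<\infty$ and, if $\bt<2$, also
\begin{equation}\label{subq}
\sup_r\,r^{2-\bt}\|D^2w^r\|_{L^\infty}<\infty .
\end{equation}
\end{definition}

Entire solutions are preserved by the substitutions $z\mapsto z_0+\delta_rz$ with $z_0\in\Rm$, by multiplication by positive constants, and by addition of affine functions of $(x,t)$. An entire solution of the Pucci class is one of the Bellman class. To see this, take $k_z=\Ld$ where $\mu(w,z,\cdot)>0$ and $k_z=\ld$ elsewhere, and use the convexity of $\Phi$.

\begin{lemma}\label{stab}
Let $w_j$ be $\vep_j$-solutions of one class, with $\vep_j\to0$ and $\sup_j\|w_j\|_{p,q}<\infty$. Put $H_j=D^2w_j^1(0)$.

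$(a)$ If $H_j$ is bounded, then after subtracting affine functions, a subsequence of $w_j$ converges locally uniformly to an entire solution of the same class.

$(b)$ If $|H_j|\to\infty$ and the class is the Pucci class, then $E(w_j;Q_1)\to0$.
\end{lemma}

\pf By Lemma \ref{basic}(a), we may assume that $w_j-Tw_j\to\tilde w$ locally uniformly, together with the time derivatives. By \eqref{dom} and dominated convergence, for all $z,z'$,
$$\mu(w_j,z',\cdot)-\mu(w_j,z,\cdot)\to\mu(\tilde w,z',\cdot)-\mu(\tilde w,z,\cdot)\quad\text{in }L^1(\nu).$$

(a) We may assume $H_j\to H$. The limit is then $\tilde w+\frac12x\cdot Hx$. Condition \eqref{entP} passes to the limit by dominated convergence. For \eqref{entB}, fix $z$ and take a weak-$*$ limit of the corresponding kernels. This preserves \eqref{ell}, evenness and homogeneity.

(b) We may assume $H_j/|H_j|\to H\ne0$. Fix $z,z'$. For almost every $y$ we have $y\cdot Hy\ne0$, and then $\mu(w_j,z,y)$ and $\mu(w_j,z',y)$ have the sign of $y\cdot Hy$ for large $j$. Hence \eqref{entP} gives $\cD_k\tilde w\equiv0$, where $k=\Ld$ on $\{y\cdot Hy>0\}$ and $k=\ld$ elsewhere. By Lemma \ref{lin}, $\tilde w\in\Pi$. This argument applies to every subsequence, and (b) follows. \qed

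\begin{thm}\label{red}
Fix one of the three classes and $\bt_*\in(\sm,\sm+1)$, with $\bt_*<2$ unless it is the Pucci class. Suppose that $\cS_\bt\subset\Pi$ for all $\bt\in(\sm,\bt_*]$. Then there is $\gm>0$ such that every $\ap\in(0,\bt_*-\sm+\gm]$ is admissible.
\end{thm}

\pf Fix $\bt\in(\sm,\bt_*]$. Choose $\kappa_0>0$ so that the pair $\bt\mp\kappa_0$ satisfies \eqref{pq}, and so that $\bt+\kappa_0<2$ if $\bt<2$.

{\it Step 1. For every $\tau>0$ there is $\kappa\in(0,\kappa_0]$ with the following property. If $w$ is a bounded $\kappa$-solution and $E(w;Q_r(z))\le r^{\bt-\kappa}\vee r^{\bt+\kappa}$ for all $z,r$, then $E(w;Q_1)\le\tau$.}

Suppose that $w_j$ are counterexamples with $\kappa_j\to0$. If $\bt<2$, the boundedness of $w_j$ gives $D^2w_j^r=\sum_{\rho\ge r}D^2(w_j)_\rho$, and so
$$|D^2w_j^r|\le C\bigl(r^{\bt-2-\kappa_j}\vee r^{\bt-2+\kappa_j}\bigr).$$
Thus $H_j$ is bounded, and any limit satisfies \eqref{subq}. If $\bt\ge2$, then $H_j$ is bounded by Lemma \ref{stab}(b). In both cases Lemma \ref{stab}(a) produces $w\in\cS_\bt$ with $E(w;Q_1)\ge\tau$, a contradiction.

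{\it Step 2. There is $\kappa=\kappa(\bt)>0$ with the following property. Let $\bt-\kappa\le p\le q\le\bt+\kappa$ and $\ap=q-\sm$. If $u$ is a classical solution with $[u]_{p;Q_1}<\infty$ and $|u|_\ap+\sup_a[f_a]_{C^\ap}\le1$, then}
\begin{equation}\label{step2}
E(u;Q_r(z))\le Cd_z^{-n-q}r^q\quad\text{for }z\in Q_1,\ r\le d_z:=(1-|x|)\wedge(1+t)^{1/\sm}.
\end{equation}

Let $\phi$ be as in Lemma \ref{cut}, and set
$$\cN=\sup_{z\in Q_1,\ r\le d_z}\frac{d_z^n\,E(u;Q_r(z))}{\phi(r/d_z)}.$$
This is finite because $\vep>0$. Fix $z$, and put $U(\zeta)=d_z^n\,u(z+\delta_\rho\zeta)$ with $\rho=d_z/2$. Then $|U|_\ap\le C$. Since $d_{z'}\ge\rho$ for $z'\in Q_\rho(z)$, we have $E(U;Q_r(\zeta))\le2^n\cN\phi(r)$ whenever $Q_r(\zeta)\subset Q_1$. By Lemma \ref{cut}, the function $v=\eta U$ satisfies
$$E(v;Q_r(\zeta))\le C_0(\cN+1)\phi(r)\qquad\text{for all }\zeta,r,$$
with $C_0$ independent of $\kappa$ and $\vep$. We take $\kappa$ from Step 1 with $\tau=1/(16C_0)$.

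For $\zeta\in Q_{1/4}$ and $|y|<1/4$, we have $\mu(v,\zeta,y)=\mu(U,\zeta,y)$. On $\{|y|\ge1/4\}$, both are $C^\ap$ functions of $\zeta$ with values in $L^1(\nu)$, since $|U|_\ap\le C$. Hence $v$ solves in $Q_{1/4}$ an equation of the same class, whose data have $C^\ap$-seminorms at most $C_1$. Put $X=C_0(\cN+1)+4C_1\kappa^{-2}$, and for $r\le\kappa/4$ let
$$w(\zeta)=\frac{v(\delta_r\zeta)}{X\phi(r)}.$$
Then $E(w;Q_s(\zeta))\le s^p\vee s^q$ for all $\zeta,s$. In $Q_{1/\kappa}$, the data of the equation for $w$ oscillate by at most
$$C_1r^\sm(2r/\kappa)^\ap/(X\phi(r))\le\kappa/2 .$$
So $w$ is a $\kappa$-solution; for \eqref{entB}, choose an index $a$ which nearly attains the supremum at the given point.

Step 1 now gives $E(U;Q_r)\le\tau X\phi(r)\le8\tau X\phi(r/2)$. This bounds the quotients defining $\cN$ for radii up to $\kappa d_z/8$. For larger radii they are bounded by a constant, since $|u|\le1$ in $Q_1$. Therefore $\cN\le\cN/2+C$. Letting $\vep\to0$, we obtain \eqref{step2}.

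{\it Step 3.} Put $\gm=\kappa(\bt_*)$. Let $\ap\le\bt_*-\sm+\gm$, and let $u$ be a classical solution for which the right side of \eqref{est} is finite. Let $\bar p>\sm$ be the supremum of all $p\le\sm+\ap$ such that $[u]_{p;Q_\rho}<\infty$ for every $\rho<1$. If $\bar p<\sm+\ap$, then Step 2 with $\bt=\bar p\wedge\bt_*$, rescaled to the cylinders $Q_\rho$, contradicts the definition of $\bar p$. So $\bar p=\sm+\ap$. One more application, in $Q_{3/4}$ and with $q=\sm+\ap$, gives \eqref{est}. \qed

\section{Convexity of entire solutions}

We begin with a growth lemma. Its proof follows an idea of Silvestre \cite{Si}.

\begin{lemma}\label{growth}
Let $v\ge0$ be bounded, with $[v]_\bt<\infty$ for some $\bt\in(\sm,\sm+1)$, and let $\M^-v\le\pa_tv$ in $\Rm$. Then for every $T>0$,
$$\int_{-T}^0\int_{|x|\ge2}v(x,t)\,d\nu(x)\,dt\le C(n,\sm,\ld,\Ld,T)\,v(0).$$
In particular, by scaling, $v(0)=0$ implies $v\equiv0$.
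\end{lemma}

\pf In the elliptic setting we regard $v$ here as constant in $t$. Let $b(x)=(1-|x|^2)_+^3$. The function $\M^-b$ is continuous and is positive on $\pa B_1$, so $\M^-b\ge-Nb$ in $B_1$ for some $N$. Let $I(t)$ be the inner integral above. With $c=2^{-n-\sm}\ld$, solve $m'=cI-Nm$, $m(-T)=0$. It suffices to prove $v\ge mb$.

If this fails, then for small $\vep>0$ the function $v-mb+\vep(t+T)$ has a negative minimum over $\R^n\times[-T,0]$, at a point with $|x|<1$ and $t>-T$. There $\M^-(v-mb)\ge cI$, because $v-mb=v$ outside $B_1$. Hence
$$\M^-v\ge cI-Nmb\ge m'b\ge\pa_tv+\vep,$$
a contradiction. \qed

\medskip
For $z,\zeta\in\Rm$, put $\Delta_\zeta w(z)=w(z)-2w(z+\zeta)+w(z+2\zeta)$. Suppose that $w$ is an entire solution and that $\Delta_\zeta w$ is bounded. With $k=k_{z+\zeta}$, we have
$$(L_k-\pa_t)\Delta_\zeta w(z)=\cD_kw(z,z+\zeta)+\cD_kw(z+2\zeta,z+\zeta)\le0 .$$
Therefore
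\begin{equation}\label{super}
\M^-\Delta_\zeta w\le\pa_t\Delta_\zeta w\quad\text{in }\Rm .
\end{equation}

\begin{thm}\label{convex}
Let $\bt<2$ and $w\in\cS_\bt$, in any of the three classes. Then $|\Delta_\zeta w|\le C_w|\zeta|^\bt$, and $w$ is a convex function of $(x,t)$.
\end{thm}

\pf By \eqref{dy}, $|\Delta_\zeta w_r|\le C_wr^\bt(1\wedge|\zeta|/r)^2$. By \eqref{dy} and \eqref{subq}, $\Delta_\zeta w^\rho\to0$ as $\rho\to\infty$. Summing gives the first assertion. Hence
$$S=\sup_{z,\ \zeta\ne0}\frac{-\Delta_\zeta w(z)}{|\zeta|^\bt}<\infty,$$
and we must show that $S\le0$.

Suppose that $S>0$. Take a maximizing sequence $(z_j,\zeta_j)$ and dyadic numbers $r_j\le|\zeta_j|<2r_j$. By \eqref{subq}, Lemma \ref{stab}(a) applies to the functions $r_j^{-\bt}w(z_j+\delta_{r_j}\cdot)$. We obtain an entire solution $\bar w$ and a vector $\bar\zeta$ with $1\le|\bar\zeta|\le2$ such that
$$\Delta_\zeta\bar w\ge-S|\zeta|^\bt\ \text{ for all }\zeta,\qquad\Delta_{\bar\zeta}\bar w(0)=-S|\bar\zeta|^\bt .$$
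By \eqref{super} and Lemma \ref{growth}, the bounded nonnegative function $\Delta_{\bar\zeta}\bar w+S|\bar\zeta|^\bt$ vanishes identically. Consequently
$$\Delta_{2\bar\zeta}\bar w(0)=\Delta_{\bar\zeta}\bar w(0)+2\Delta_{\bar\zeta}\bar w(\bar\zeta)+\Delta_{\bar\zeta}\bar w(2\bar\zeta)=-4S|\bar\zeta|^\bt .$$
This is impossible, since $|2\bar\zeta|^\bt\le2^\bt|\bar\zeta|^\bt<4|\bar\zeta|^\bt$. \qed

\section{$C^{\sm+\ap}$-regularity for nonlocal Bellman equations}

In this section $1<\sm<2$. We consider convex functions $W$ on $\R^n$ such that
\begin{equation}\label{A}
W(0)=0,\qquad0\le W\le A\,R^{\sm+1/2}\ \text{ in }B_R\ \text{ for all }R\ge1 .
\end{equation}
For $R\ge1$, the Lipschitz constant of such a function in $B_R$ is $\lesssim AR^{\sm-1/2}$. The idea is to compare the origin with a nearby point at which $W$ is $C^{1,1}$.

\begin{lemma}\label{good}
If $W$ is convex and satisfies \eqref{A}, there is $x_1\in\overline B_1$ such that
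\begin{align*}
\mu(W,x_1,y)&\lesssim A|y|^2&&\text{for }|y|\le1,\\
\mu(W,x_1,y)-\mu(W,0,y)&\lesssim A|y|^{\sm-1/2}&&\text{for }|y|\ge1 .
\end{align*}
\end{lemma}

\pf The function $W-8A|x|^2$ vanishes at $0$ and is nonpositive for $1\le|x|\le2$. So its maximum over $\overline B_2$ is attained at some $x_1\in\overline B_1$, and this gives the first bound. The second follows from $W(x_1)\ge W(0)$ and the Lipschitz bound in $B_{2|y|}$. \qed

\begin{lemma}\label{time}
Let $w$ be a convex entire solution with $[w]_{\sm+\ap}<\infty$, where $\ap\le1/2$. If $W=w(\cdot,0)$ satisfies \eqref{A}, then
$$\pa_tw(0,0)-\pa_tw(x_1,0)\lesssim\Ld A\qquad\text{for every }x_1\in\overline B_1 .$$
\end{lemma}

\pf Put $v=\pa_tw$. Subtracting a multiple of $t$, we assume $v(x_1,0)=0$. The tangent plane at $(x_1,0)$ gives $w(x,t)\ge-CA(1+|x|)$. By convexity in $t$, for $s>0$,
\begin{equation}\label{vs}
v(x,-s)\le\frac{W(x)-w(x,-s)}s\lesssim\frac{A(1+|x|)^{\sm+1/2}}s,\qquad v(x,-s)\le v(x,0).
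\end{equation}
By Lemma \ref{basic}(b), $v$ grows at most like $|z|^\ap$. So
$$B=\sup_x\frac{v^+(x,0)}{(1\vee|x|)^{1/2}}$$
is finite, and we may assume $B>0$. Let $R,N\ge1$ and $s=R^\sm/\Ld$. The function
$$\psi(x,t)=(1+|x/R|^2)^{3/8}+C_1(1+t/s)$$
satisfies $\M^+\psi<\pa_t\psi$ for a suitable $C_1=C_1(n,\sm)$. We use the first bound of \eqref{vs} for $|x|\le NR$ and the second for $|x|\ge NR$. This gives, at time $-s$,
$$v\le R^{1/2}\bigl(C\Ld AN^3+BN^{-1/4}\psi\bigr)=:\Psi .$$

The quotients $v_h=(w(x,t)-w(x,t-h))/h$ satisfy $v_h\le v$ by convexity, and $\M^+v_h\ge\pa_tv_h$ by \eqref{entB}. Since $v_h-\Psi\to-\infty$ as $|x|\to\infty$, the maximum of $v_h-\Psi$ over $\R^n\times[-s,0]$ is attained. By the differential inequalities, it is attained at time $-s$. Letting $h\to0$, we get $v\le\Psi$ at time $0$. Taking $R=1\vee|x|$ yields
$$B\le C\Ld AN^3+(2+C_1)N^{-1/4}B .$$
For $N=N(n,\sm)$ large, we conclude that $v(0,0)\le B\lesssim\Ld A$. \qed

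\begin{thm}\label{lower}
Let $1<\sm<2$. There is $c=c(n,\sm)>0$ such that every $\ap\le c\,\ld/\Ld$ is admissible for the Bellman class, in both settings.
\end{thm}

\pf Let $\ap\le(2-\sm)/8$, $\bt=\sm+\ap$ and $w\in\cS_\bt$. By Theorem \ref{convex}, $w$ is convex. After subtracting an affine function, $W=w(\cdot,0)$ satisfies
$$0=W(0)\le W(y)\le\mu(W,0,y)\le C_w|y|^\bt .$$
Put $dm=W\,d\nu$. We claim that
\begin{equation}\label{hole}
\ld\,m(B_r)\lesssim\Ld\int_{|y|\ge r}\Bigl(\frac r{|y|}\Bigr)^{1/2}dm(y)\qquad\text{for all }r>0 .
\end{equation}

By scaling, we may take $r=1$. Since $W$ is nonnegative and subharmonic, $\sup_{B_R}W\lesssim R^\sm m(B_{3R}\setminus B_{2R})$. Hence \eqref{A} holds with $A\lesssim\int_{|y|\ge1}|y|^{-1/2}dm$. Take $x_1$ from Lemma \ref{good}, and use \eqref{entB} with $z=(x_1,0)$ and $z'=0$. With $k=k_z$, it gives
\begin{align*}
2\ld\,m(B_1)&\le\int_{B_1}\mu(W,0,y)\,k\,d\nu\\
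&\le\int_{B_1}\mu(W,x_1,y)\,k\,d\nu+\int_{|y|\ge1}\bigl[\mu(W,x_1,y)-\mu(W,0,y)\bigr]k\,d\nu\\
&\qquad+\pa_tw(0,0)-\pa_tw(x_1,0).
\end{align*}
By Lemmas \ref{good} and \ref{time}, the right side is $\lesssim\Ld A$. This proves \eqref{hole}.

For $r_0>0$, the integral $J=\int_{|y|\ge r_0}|y|^{-2\ap}dm$ is finite. Multiplying \eqref{hole} by $r^{-1-2\ap}$ and integrating over $r>r_0$, we obtain
$$\frac\ld{2\ap}\,J\le\frac{C(n,\sm)\,\Ld}{1/2-2\ap}\,J .$$
If $\ap\le c\,\ld/\Ld$, this forces $J=0$ for every $r_0$, and so $W\equiv0$.

Applying this to the time translates of $w$, we see that $w$ is affine in $x$ at each time. Then \eqref{entB} reads $\pa_tw(z)\le\pa_tw(z')$ for all $z,z'$, so $\pa_tw$ is constant and $w\in\Pi$. Theorem \ref{red} completes the proof. \qed

\medskip
For homogeneous kernels, the same comparison can be made separately on each line through the origin. We are then free to change variables linearly, and the ellipticity constants drop out.

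\begin{thm}\label{stable}
Let $1<\sm<2$. There is $\ap_0=\ap_0(n,\sm)>0$ such that, for all $0<\ld\le\Ld$, every $\ap\le\ap_0$ is admissible for the stable class in the elliptic setting.
\end{thm}

\pf Let $\bt=\sm+\ap<2$ and $W\in\cS_\bt$. As above, we may assume that $W$ is convex and $0\le W\le C_W|x|^\bt$. Suppose that $W\not\equiv0$. Let $V\ne\R^n$ be the subspace of all $y$ such that $W=0$ on $\R y$. It suffices to find $x_1$ such that
\begin{equation}\label{lines}
\int_0^\infty\bigl[\mu(W,0,ty)-\mu(W,x_1,ty)\bigr]\frac{dt}{t^{1+\sm}}>0\qquad\text{for all }y\notin V .
\end{equation}
Indeed, this gives $\cD_kW(0,x_1)>0$ for every homogeneous kernel, contrary to \eqref{entB}. Thus $\cS_\bt\subset\Pi$, and Theorem \ref{red} applies.

By convexity, $W$ is invariant under translations by $V$. Passing to the quotient, which only lowers the dimension, we assume $V=\{0\}$. Note that \eqref{lines} is invariant under linear changes of variables and under multiplication of $W$ by positive constants.

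For $s>0$, let $\|\cdot\|_s$ be the norm with unit ball $\{y:\mu(W,0,y)\le s\}$. It is nonincreasing in $s$, and $\|y\|_s\le C_Ws^{-1/\bt}|y|$. Set
$$F_h(y)=\int_0^\infty\bigl(\mu(W,0,ty)\wedge h\bigr)\frac{dt}{t^{1+\sm}}=\frac1\sm\int_0^h\|y\|_s^\sm\,ds\le C_Wh^{\ap/\bt}|y|^\sm .$$
By Minkowski's inequality, $F_h^{1/\sm}$ is a norm. Its unit ball $K_h$ decreases continuously in $h$, and $h^{n\ap}|K_h|\to\infty$ as $h\to\infty$. So $h^{n\ap}|K_h|$ attains its minimum over $[1,\infty)$. Dividing $W$ by the minimizer, we may assume that
\begin{equation}\label{vol}
|K_1|\le h^{n\ap}|K_h|\qquad\text{for all }h\ge1 .
\end{equation}

Let $\theta\in(0,1/5]$, to be chosen, and define $\tau\in(0,1)$ by $\bigl(\frac{1+\tau}{1-\tau}\bigr)^\sm=1+\theta$. If $K'\subset K$ are symmetric convex bodies with $|K|\le(1+\tau^n)|K'|$, then $K\subset\frac{1+\tau}{1-\tau}K'$. Otherwise, for some $y\in K$, the three sets $K'$ and $\pm(1-\tau)y+\tau K'$ would be disjoint subsets of $K$.

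Suppose that $n\ap\le\log(1+\tau^n)$. By \eqref{vol}, we can divide $[1,h]$ into at most $1+\log h$ intervals, on each of which the volume drops by a factor at most $1+\tau^n$. Hence
$$F_h\le(1+\theta)^{1+\log h}F_1\le(eh)^\theta F_1 .$$
For $h\ge2$, it follows that
$$(h-1)\|y\|_h^\sm\le\sm\bigl(F_h(y)-F_1(y)\bigr)\lesssim\theta\,h^{1/5}F_1(y).$$
By John's ellipsoid theorem, we can choose coordinates in which $|y|^\sm\le\theta F_1(y)\le n|y|^\sm$. Then $\|y\|_h^\sm\lesssim h^{-4/5}|y|^\sm$ for $h\ge2$, which gives
$$W(y)\le\mu(W,0,y)\lesssim(1+|y|)^{5\sm/4}.$$
Thus \eqref{A} holds with $A\lesssim1$. On the other hand, for $|y|=1$,
$$\int_0^1\mu(W,0,ty)\frac{dt}{t^{1+\sm}}\ge F_1(y)-1\ge\frac1\theta-1 .$$
With $x_1$ from Lemma \ref{good}, the integral in \eqref{lines} is therefore at least $1/\theta-C(n,\sm)$ for $|y|=1$. We choose $\theta=\theta(n,\sm)$ to make this positive. By homogeneity in $y$, \eqref{lines} follows. \qed

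\section{Singular solutions of Bellman equations with smooth kernels}

We now show that Theorem \ref{lower} is sharp up to the value of the constant.

\begin{thm}\label{example}
Let $n\ge1$ and $1<\sm<2$. There is $c_0=c_0(n,\sm)\in(0,2-\sm)$ with the following property. If $0<\ap\le c_0$ and $\ld/\Ld\le c_0\ap$, then there are kernels $k_a$ satisfying \eqref{ell} and
$$|y|^i|D^ik_a(y)|\le C(n,\sm,i)\,\Ld\qquad\text{for all }i\ge1,$$
a bounded family of constants $c_a$, and a bounded Lipschitz function $u\in C^{\sm+\ap}(\R^n)$ such that
$$\sup_a\,(L_{k_a}u+c_a)=0\quad\text{in }B_1,$$
and $u$ is not of class $C^{\sm+\ap'}$ near the origin for any $\ap'>\ap$.
\end{thm}

\pf Put $\bt=\sm+\ap$, with $\ap\le(2-\sm)/2$. The constants in Steps 1--3 are independent of $\ap$. We first take $n=1$. We shall construct a function $U$ such that every small $a\ne0$ is a maximum point of $L_{k_a}U$ for a suitable kernel $k_a$.

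{\it Step 1. The profile.} For $0\le\eta\le(\sm-1)/4$, let
$$w(x)=|x|^\bt+\eta\int_0^x|y|^{\bt-1}\sin(\log|y|)\,dy .$$
With $b=e^{2\pi}$, we have $w(bx)=b^\bt w(x)$. Also $\mu(w,0,y)=2|y|^\bt$ and $w''\ge\frac{\sm-1}2|x|^{\bt-2}$. Fix smooth even probability densities $\theta_{1}$ and $\theta_{-1}$, compactly supported in $\{\sin\log|y|>0\}$ and $\{\sin\log|y|<0\}$ respectively. For $|s|\le1$, put
$$\theta_s=\tfrac{1+s}2\theta_1+\tfrac{1-s}2\theta_{-1},\qquad G_s(x)=\int\mu(w,x,y)\theta_s(y)\,dy=2(\theta_s*w-w)(x).$$
The function $G_s$ is $C^1$, and $(\theta_s*w)''$ is bounded on $[-1,1]$. So there is $\rho\in(0,1)$, independent of $\eta$ and $s$, such that
\begin{equation}\label{G1}
G_s''\le-1\qquad\text{for }0<|x|\le\rho .
\end{equation}

For $x,y\ne0$ we have
$$|x+y|^\bt+|x-y|^\bt\le2(x^2+y^2)^{\bt/2}<2|x|^\bt+2|y|^\bt .$$
Thus for $\eta=0$ we have $G_s(x)<G_s(0)$ when $x\ne0$, and $G_s(x)\to0<G_s(0)$ as $|x|\to\infty$. By compactness, $G_s(0)-G_s(x)$ then has a positive lower bound for $|x|\ge\rho$, uniformly in $s$ and $\bt$. The odd part of $w$ changes $G_s$ by at most $C\eta$. So we can fix $\eta>0$ such that
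\begin{equation}\label{G2}
G_s(x)\le G_s(0)\qquad\text{for }|x|\ge\rho .
\end{equation}
Finally, $G_s'(0)=2\eta\int|y|^{\bt-1}\sin(\log|y|)\,\theta_s\,dy$. Hence there are $c_1>0$ and $\rho_1\in(0,\rho/2)$ such that
\begin{equation}\label{G3}
G_1'\ge c_1\quad\text{and}\quad G_{-1}'\le-c_1\qquad\text{on }[-\rho_1,\rho_1].
\end{equation}
We set $J=\{\rho_1/b\le|x|\le\rho_1\}$ and $J'=\{\rho_1/(2b)\le|x|\le2\rho_1\}$.

{\it Step 2. The fractional Laplacian.} Let $U=\chi w$, where $\chi\in C_c^\infty(-2,2)$ equals $1$ on $[-1,1]$. For $r=b^{-j}$ with $j\ge1$, put
$$V(x)=r^{-\bt}U(rx)=\chi(rx)w(x),\qquad g(x)=\int\bigl[\mu(V,x,y)-\mu(V,0,y)\bigr]d\nu(y).$$
Uniformly in $r$, we have $|V^{(i)}(x)|\lesssim|x|^{\bt-i}$ for $i\le4$, and so $[V']_{C^{\bt-1}(\R)}\lesssim1$.

Let $|x|\le1/(2r)$. For $|y|\ge|x|/2$, the integrand is $O(|x||y|^{\bt-1})$. For $|y|\le|x|/2$, it equals $-2|y|^\bt+O(|x|^{\bt-2}y^2)$. Hence
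$$\Bigl|g(x)+\frac4\ap\Bigl(\frac{|x|}2\Bigr)^\ap\Bigr|\lesssim|x|^\ap .$$
For small $\ap$, this gives the first two of the following bounds:
\begin{equation}\label{g}
g\le0\ \text{ for }|x|\le\frac1{2r},\qquad g\ge-\frac C\ap\ \text{ on }J,\qquad|g'|+|g''|\le C\ \text{ on }J' .
\end{equation}
For the third, split $V$ by a fixed cutoff supported in $\{|x|<\rho_1/(4b)\}$. On $J'$, the inner piece is convolved with a smooth kernel. The outer piece has bounded derivatives of orders $2,3,4$, and its first derivative is $O(|x|^{\bt-1})$ with $\bt-1\le\sm-1/2$. So we may differentiate twice under the integral sign.

{\it Step 3. Placing the maximum.} Put $\vep=c_2\ap$ with $c_2$ small, and $F_s=G_s+\vep g$. Fix $x\in J$. By \eqref{G3} and \eqref{g}, there is $s\in[-1,1]$ with $F_s'(x)=0$. We claim that
\begin{equation}\label{max}
F_s(x')\le F_s(x)\qquad\text{for all }|x'|\le1/(2r).
\end{equation}
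On the component $I$ of $J'$ containing $x$, the function $F_s$ is concave by \eqref{G1} and \eqref{g}. So \eqref{max} holds there. If $x'\notin I$, then $|x'-x|\ge c_3:=\rho_1/(2b)$. Since $|G_s'(x)|\le C\vep$, \eqref{G1} gives
$$G_s(x')\le G_s(x)+C\vep-c_3^2/2\qquad\text{for }x'\in[-\rho,\rho]\setminus I .$$
This includes $x'=0$, so by \eqref{G2} it also holds for $|x'|\ge\rho$. Moreover $\vep(g(x')-g(x))\le Cc_2$ by \eqref{g}. Thus \eqref{max} holds if $c_2$ is small.

{\it Step 4. The equation.} Choose $j_0\ge1$ such that $\theta_{\pm1}$ are supported in $\{|y|\le b^{j_0}/2\}$, and put $r_0=\rho_1b^{-j_0}$. Every $a$ with $0<|a|\le r_0$ can be written as $a=rx$ with $x\in J$, $r=b^{-j}$ and $j\ge j_0$. With $s$ as in Step 3, define
$$k_a(y)=\vep+|y/r|^{1+\sm}\theta_s(y/r).$$
Then $L_{k_a}U(rx')=r^\ap F_s(x')+\text{const}$ for $|x'|\le1/(2r)$. By \eqref{max}, $L_{k_a}U$ attains its maximum over $[-1/2,1/2]$ at $a$. With $c_a=-L_{k_a}U(a)$, we obtain
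$$\sup_a\,(L_{k_a}U+c_a)=0\qquad\text{for }0<|x|\le r_0 .$$
Since $U\in C^\bt$ has compact support, the functions $L_{k_a}U$ are uniformly bounded and equicontinuous. So the $c_a$ are bounded, and the equation also holds at $0$.

For $n\ge2$, take $u(x)=U(x_1)$ and
$$k_a(y)=\vep/c_{n,\sm}+|y/r|^{n+\sm}\theta_s(y_1/r)\,\psi(y'/r).$$
Here $\psi\in C_c^\infty(\R^{n-1})$ is an even probability density and $c_{n,\sm}=\int(1+|y'|^2)^{-(n+\sm)/2}dy'$. Integrating in $y'$, we recover the one-dimensional operators. In every dimension, $\ap\lesssim k_a\lesssim1$ and $|y|^i|D^ik_a|\le C(n,\sm,i)$.

It remains to multiply the equation by a suitable constant and to rescale $B_{r_0}$ to $B_1$. The last assertion follows from $\mu(U,0,y)=2|y|^\bt$ for $|y|\le1$, as $\bt<2$. \qed

\medskip
\rk Take $\ap=\ld/(c_0\Ld)$ when this is at most $c_0$, and use $\ap_*\le1$ otherwise. Together with Theorem \ref{lower}, this gives $c\,\ld/\Ld\le\ap_*\le C\,\ld/\Ld$ in both settings.

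\section{$C^{2,\gm}$-estimates for nonlocal Pucci equations and Applications}

Throughout this section, $\cS_\bt$ refers to the Pucci class.

\begin{lemma}\label{below2}
If $\sm<\bt<2\wedge(\sm+1)$, then $\cS_\bt\subset\Pi$.
\end{lemma}

\pf If $w\in\cS_\bt$, then $\mu(w,z,y)\ge0$ by Theorem \ref{convex}. So \eqref{entP} says that $\cD_kw\equiv0$ for $k\equiv\Ld$, and Lemma \ref{lin} applies. \qed

\medskip
We turn to the critical exponent $\bt=2$, with $1<\sm<2$. By Theorem \ref{lower}, we can fix $\ap_1<2-\sm$ which is admissible for the Bellman class. Put $p=\sm+\ap_1/2$ and $q=(3+\sm)/2$. Then $p<2<q$, and \eqref{pq} holds. For $w\in\cS_2$ with $[w]_2\le1$, and for $z\in\Rm$ and dyadic $r$, define
$$e(z,r)=\bigl\|r^{-2}w(z+\delta_r\cdot)\bigr\|_{p,q}\le1,\qquad H(z,r)=D^2w^r(z).$$
The next lemma says that the excess $e$ decays once it is small compared with the averaged Hessian $H$.

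\begin{lemma}\label{flat}
There are a dyadic number $\rho<1$ and $N\ge1$, independent of $w,z,r$, such that
\begin{equation}\label{incr}
|H(z,\rho r)-H(z,r)|\le Ne(z,r),
\end{equation}
and such that $|H(z,r)|\ge3Ne(z,r)$ implies $e(z,\rho^ir)\le2^{-i}e(z,r)$ for all $i\ge0$.
\end{lemma}

\pf Choose $\rho$ with $2\rho^{q-2}\le1/2$. Then \eqref{incr} follows from \eqref{dy} if $N$ is large. It suffices to prove that, for large $N$,
\begin{equation}\label{one}
|H(0,1)|\ge Ne(0,1)\quad\text{implies}\quad e(0,\rho)\le e(0,1)/2 .
\end{equation}
Indeed, if $|H(z,r)|\ge3Ne(z,r)$, then \eqref{incr} and induction give $|H(z,\rho^ir)|\ge Ne(z,r)$, so that \eqref{one} applies at every step.

By scaling,
$$e(0,\rho)=\rho^{q-2}\sup_{z,r}\frac{E(w;Q_r(z))}{r^p(\rho+r+|z|)^{q-p}} .$$
The terms with $r+|z|\ge1$ contribute at most $2\rho^{q-2}e(0,1)\le e(0,1)/2$. The others contribute at most $\rho^{p-2}[w]_{p;Q_1}$. So if \eqref{one} fails for arbitrarily large $N$, then after dividing by $e(0,1)$ we obtain entire solutions $w_j$ with
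\begin{equation}\label{contra}
\|w_j\|_{p,q}=1,\qquad|D^2w_j^1(0)|\to\infty,\qquad[w_j]_{p;Q_1}\ge\rho^{2-p}/2 .
\end{equation}
By Lemma \ref{stab}(b), $E(w_j;Q_1)\to0$.

We next show that $[w_j]_{\sm+\ap_1;Q_1}$ is bounded. The function $\tilde w=w_j-Tw_j$ is an entire solution of the Bellman class. Let $v=\chi(x)\tilde w$, where $\chi\in C_c^\infty(B_4)$ equals $1$ in $B_3$. For $z\in Q_2$, put
$$f_z=\cD_{k_z}\tilde w(\cdot,z)-(L_{k_z}-\pa_t)v .$$
By \eqref{entB},
$$\sup_{z\in Q_2}(L_{k_z}v+f_z)-\pa_tv=0\quad\text{in }Q_2 .$$
By Lemma \ref{basic}(a), $v$ is bounded and Lipschitz on $\R^n\times(-2^\sm,0]$, uniformly in $j$. The increments of $f_z$ in $Q_2$ involve only integrals over $|y|\ge1$. By the last assertion of Lemma \ref{basic}(b) and $q-1<\sm$, the $f_z$ are uniformly Lipschitz in $Q_2$. Since $\ap_1$ is admissible, $[w_j]_{\sm+\ap_1;Q_1}\le C$.

Thus $E(w_j;Q_r(z))\le Cr^{\sm+\ap_1}\wedge E(w_j;Q_1)$ whenever $Q_r(z)\subset Q_1$. As $p<\sm+\ap_1$, we get $[w_j]_{p;Q_1}\to0$, which contradicts \eqref{contra}. \qed

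\begin{lemma}\label{at2}
If $1<\sm<2$, then $\cS_2\subset\Pi$.
\end{lemma}

\pf Let $w\in\cS_2$ with $[w]_2\le1$. Here $r$ ranges over the integer powers of $\rho$.

{\it Step 1. The Hessian of $w$ is bounded.} If $e(z,1)=0$, then $w$ is an element of $\Pi$ up to the time of $z$. So $H(z,r)$ is one and the same matrix for all such $z$ and all $r$.

Suppose that $e(z,1)>0$. If $|H(z,\rho^{-i})|\ge3N$, then Lemma \ref{flat} gives $e(z,1)\le2^{-i}$. Hence $|H(z,r)|<3N$ for all large $r$. At the largest $r$ with $|H(z,r)|\ge3N$, if there is one, we have $|H(z,r)|\le4N$ by \eqref{incr}. By Lemma \ref{flat}, we then have $|H|\le6N$ at all smaller scales. Letting $r\to0$, we conclude that $|\mu(w,z,y)|\le C_w|y|^2$.

{\it Step 2. The blow-down is a polynomial.} Let $R_j=\rho^{-j}$. By Step 1 and Lemma \ref{stab}(a), a subsequence of $w_j=R_j^{-2}w(\delta_{R_j}\cdot)$ converges, up to affine functions, to an entire solution $w_\infty$. For a unit vector $\xi$, put
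$$m(\xi)=\inf_{z,\ h>0}h^{-2}\mu(w,z,h\xi).$$
This is finite, and $\pa_{\xi\xi}w_\infty\ge m(\xi)$. Given $\vep>0$, choose $z_0$ and $h$ such that
$$v=h^{-2}\mu(w,\cdot,h\xi)-m(\xi)$$
satisfies $v(z_0)\le\vep$. The function $v$ is bounded and nonnegative, and $\M^-v\le\pa_tv$ by \eqref{super}.

The functions $v(z_0+\delta_{R_j}\cdot)+m(\xi)$ are second difference quotients of $w_j$ with step $h/R_j\to0$, translated by vectors tending to zero. So they converge to $\pa_{\xi\xi}w_\infty$ as distributions, and hence weak-$*$ in $L^\infty$. Lemma \ref{growth} gives
$$\int_{-T}^0\int_{|x|\ge2}\bigl(\pa_{\xi\xi}w_\infty-m(\xi)\bigr)\,d\nu(x)\,dt\le C_T\,\vep .$$
Since $\vep$ and $T$ are arbitrary, $\pa_{\xi\xi}w_\infty=m(\xi)$ for $|x|\ge2$. Using Lemma \ref{growth} at smaller scales, we get the same equality almost everywhere.

Thus $D^2w_\infty$ is a constant matrix $H_\infty$, and $\xi\cdot H_\infty\xi=m(\xi)$. By \eqref{entP}, $\pa_tw_\infty$ is constant as well. So $w_\infty\in\Pi$.

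{\it Step 3. Conclusion.} If $H_\infty=0$, then $\mu(w,z,y)\ge0$ everywhere, and $w\in\Pi$ as in Lemma \ref{below2}.

Suppose that $H_\infty\ne0$. Along the subsequence, $H(0,R_j)\to H_\infty$. Also $e(0,R_j)=\|w_j\|_{p,q}\to0$. Indeed, $E(w_j;Q_R)\to0$ for every $R$, while $E(w_j;Q_r(z))\le r^2$ for all $r>0$, and $p<2<q$. For large $j$, Lemma \ref{flat} therefore gives $e(0,1)\le2^{-j}$. Hence $e(0,1)=0$, that is, $w\in\Pi$. \qed

\medskip
We arrive at our main result.

\begin{thm}\label{main}
Let $0<\ld\le\Ld$ be arbitrary.

$(a)$ If $1<\sm<2$, there is $\gm=\gm(n,\sm,\ld,\Ld)\in(0,\sm-1)$ such that every $\ap\in(0,2-\sm+\gm]$ is admissible for the Pucci class, in both settings. In particular, with $\ap=2-\sm+\gm$, every classical solution of \eqref{pucci} satisfies
$$\|D^2u\|_{C^\gm(Q_{1/2})}+\|\pa_tu\|_{C^\ap(Q_{1/2})}\le C\bigl(|u|_\ap+[f]_{C^\ap(Q_1)}\bigr).$$

$(b)$ If $0<\sm\le1$, every $\ap\in(0,1)$ is admissible for the Pucci class in the elliptic setting.
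\end{thm}

\pf By Lemmas \ref{below2} and \ref{at2}, Theorem \ref{red} applies with $\bt_*=2$ in case (a), and with any $\bt_*<\sm+1$ in case (b). \qed

\medskip
We apply this to the Dirichlet problem
\begin{equation}\label{DP}
\M^+u=f\ \text{ in }B_1,\qquad u=g\ \text{ in }\R^n\setminus B_1,
\end{equation}
where $f$ and $g$ are bounded and Lipschitz. By \cite[Theorem 1.3]{Se}, it has a unique viscosity solution, which is continuous in $\R^n$ and classical in $B_1$. This solution may be quite irregular across $\pa B_1$. That causes no difficulty, because $|u|_\ap$ measures the tails in $L^1_\omega$.

\begin{cor}\label{dir}
The viscosity solution of \eqref{DP} belongs to $C^{2,\gm}_{\rm loc}(B_1)$ if $\sm>1$. If $\sm\le1$, it belongs to $C^\bt_{\rm loc}(B_1)$ for every $\bt<1+\sm$.
\end{cor}

\pf Put $d(x)=1\wedge\bigl||x|-1\bigr|$, and consider the property
\begin{equation}\label{boot}
|u(x+h)-u(x)|\le C\bigl(|h|/d(x)\bigr)^\ap\qquad\text{for all }x,h\in\R^n .
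\end{equation}
It holds for some small $\ap>0$. This follows from the interior H\"older estimate \cite[Theorem 12.1]{CS1}, which involves only $\sup|u|$ and $\sup|f|$.

Suppose that \eqref{boot} holds for an admissible $\ap$. For $x_0\in B_1$, let $\rho=d(x_0)/2$ and $U=u(x_0+\rho\,\cdot)$. Since $\ap<1$, the average of $d^{-\ap}$ over any ball of radius $\rho$ is at most $C\rho^{-\ap}$. Hence \eqref{boot} gives $|U|_\ap\le C$, and Theorem \ref{main} gives
\begin{equation}\label{scaled}
[U]_{\sm+\ap;B_{1/2}}\le C,\qquad\text{uniformly in }x_0 .
\end{equation}
This implies \eqref{boot} with any exponent less than $1\wedge(\sm+\ap)$. After finitely many steps, \eqref{scaled} holds for any given $\ap$ in the range of Theorem \ref{main}. \qed

\medskip
Our last theorem shows that the exponent $1+\sm$ in Corollary \ref{dir} is optimal.

\begin{thm}\label{ceiling}
Let $0<\sm<2$ and $\ld<\Ld$. There is $g\in C_c^\infty(\R^n)$ such that the solution of \eqref{DP} with $f=0$ is not of class $C^\bt$ near the origin for any $\bt>1+\sm$.
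\end{thm}

\pf Let $\chi\in C_c^\infty(B_6\setminus\overline B_2)$ equal $1$ on $B_5\setminus B_3$. Let $\psi\in C_c^\infty(\R^n\setminus\overline B_7)$ be nonnegative and nonzero. Denote by $u_s$ the solution with exterior data $x_1^3\chi+s\psi$, and by $u_\pm$ the solutions with exterior data $\pm\psi$. By comparison, $u_s(0)$ is continuous in $s$, and $u_s/|s|\to u_\pm$ as $s\to\pm\infty$. Also $\pm u_\pm\ge0$, and the equation at $0$ shows that $\pm u_\pm(0)>0$. So we can fix $s$ such that $u=u_s$ vanishes at $0$. Then
$$\mu(u,0,y)=0\qquad\text{for }3<|y|<5 .$$

We check that $u\in W^{1,1}(\R^n)$. For a unit vector $\xi$ and small $\vep>0$, the function $b=(1-\xi\cdot x)_+^\vep$ satisfies $\M^+b\le-c<0$ in $B_1$. By homogeneity, it is enough to see this at $0$, where $\mu(b,0,y)\to-\mathbf 1_{\{|\xi\cdot y|>1\}}$ in $L^1(\nu)$ as $\vep\to0$. Since $\M^+(\pm u\mathbf 1_{B_1})\ge-C$ in $B_1$, comparison gives $|u|\le Cd^\vep$ there. Interpolating with \eqref{scaled} for an exponent $\sm+\ap>1$, we get $|Du|\le Cd^{\vep'-1}$ in $B_1$ for some $\vep'>0$. As $u$ is continuous, $u\in W^{1,1}(\R^n)$.

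Suppose that $u$ is $C^\bt$ near $0$, with $\bt>1+\sm$. Then $h\mapsto\mu(u,he_1,\cdot)$ is differentiable at $h=0$ with values in $L^1(\nu)$, and its derivative is $\mu(\pa_1u,0,\cdot)$. For small $y$ this follows from dominated convergence, and for the remaining $y$ from $u\in W^{1,1}$. Therefore
$$\lim_{h\downarrow0}\frac{\M^+u(he_1)+\M^+u(-he_1)-2\M^+u(0)}h=(\Ld-\ld)\int_{\{\mu(u,0,\cdot)=0\}}|\mu(\pa_1u,0,y)|\,d\nu .$$
The left side is zero by the equation. The right side is positive, because $\mu(\pa_1u,0,y)=6y_1^2-2\pa_1u(0)$ for $3<|y|<5$. This is a contradiction. \qed

\end{document}
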